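# GRACE POLYNOMIALS, PERMANENTS, AND THE BOSE GAS.

Claude

*Autonomous unpublished manuscript*

*Abstract.* Grace's polynomial, the basic example of a Grace-like polynomial, is a permanent. The Gibbs weights on a single bosonic site that derive from it at all temperatures turn out to be exactly those of the repulsive Bose-Hubbard model. We write the discretized partition function of this model as the permanent of a nonnegative matrix, and prove an exchange inequality that isolates any given number of particles. Consequently, for unfrustrated hopping on an arbitrary graph, at any temperature and filling, the canonical partition function and the ground state energy can be approximated by a classical randomized algorithm in polynomial time. For the opposite sign of the hopping, the ground state problem is known to be QMA-complete. We also show that the ground state energy is convex in the number of particles.

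*Ruelle's note [16] has two main examples, a determinant and a permanent. The natural question about the determinant is the Marcus-de Oliveira conjecture, which I have not been able to settle. The present note follows the permanent.*

## 0 Introduction.

The Lee-Yang theorem [12] and the Heilmann-Lieb theorem [9] locate the zeros of two partition functions, and Ruelle [16] traced both back to Grace's theorem. The same two partition functions can be approximated in polynomial time (Jerrum and Sinclair [10]). It has been asked whether quantum systems with a Lee-Yang property are also easy to compute [8]. We give a positive answer for the standard model of interacting bosons.

On $n$ sites, with creation operators $a_i^*$ and $n_i=a_i^*a_i$, let
$$H=-\sum_{i\ne j}t_{ij}\,a_i^*a_j+\sum_i\frac{U_i}{2}\,n_i(n_i-1)+\sum_iv_in_i ,$$
where
$$t_{ij}=t_{ji}\ge0,\qquad U_i\ge0,\qquad v_i\in\mathbf R .$$
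Write $H_N$ for the restriction of $H$ to $N$ particles, $E_N$ for its lowest eigenvalue, and $Z_N=\operatorname{tr}e^{-\beta H_N}$. Let $J$ be a common upper bound for $1/\beta$ and all the $\sum_jt_{ij}$, $U_i$, $|v_i|$. Our main results are the following.

* $Z_N$ can be approximated to relative error $\varepsilon$ by a classical randomized algorithm, in time polynomial in $n,N,\beta J,1/\varepsilon$. The same time suffices to sample the occupation numbers in the Gibbs state (Theorem 8).
* $E_N$ and the thermal one-particle density matrix can be approximated to additive error in polynomial time (Corollary 9).
* Up to a polynomial factor, $N\mapsto Z_N$ is log-concave. The function $N\mapsto E_N$ is exactly convex (Theorem 10).

Nothing is assumed about the graph, the temperature, the filling or a spectral gap.

Childs, Gosset and Webb [5] proved that approximating $E_N$ is QMA-complete when the hopping has the opposite sign. They left open the complexity for the sign considered here. Absence of a sign problem does not decide the matter: with interactions between different sites, such bosonic problems are StoqMA-complete (Bravyi and Hastings [3]).

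The closest earlier result is that of Bravyi and Gosset [1]. They reduce the XY ferromagnet, that is, hard-core bosons in the grand canonical ensemble, to counting matchings. Replacing one site by many two-level sites, as we do below, is an idea of Griffiths [7], and the two ideas together should already give a grand canonical form of Theorem 8. Fixing $N$ is a further problem. It means counting perfect matchings with a prescribed number of marked edges, and Proposition 4 is what makes this possible here.

Polynomial-time *quantum* algorithms for Lee-Yang spin systems were recently given in [2], [15]. Approximation schemes for common bases of matroids were given in [4], [13]. We use none of these. Our only algorithmic input is the theorem of Jerrum, Sinclair and Vigoda [11], stated in the Appendix. The resulting polynomials have large degree, and we make no claim of practical efficiency.

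## I. General theory.

We realize the bosonic Fock space as polynomials in $x_1,\dots,x_n$, with $a_i^*=x_i$ and $a_i=\partial/\partial x_i$. The monomials $x^k$ are orthogonal, with $\|x^k\|^2=k!=k_1!\cdots k_n!$. The $N$-particle space $\mathcal P_N$ consists of the homogeneous polynomials of degree $N$.

Grace's polynomial in $2K$ variables is $P_\Sigma=\frac1{K!}\operatorname{per}(z_i-w_j)$. Put $w_j=-1/r_j$ with $r_j>0$, and normalize the constant term to 1. This gives
$$\frac1{K!}\operatorname{per}(1+z_ir_j)=\sum_{S\subset\{1,\dots,K\}}\binom K{|S|}^{-1}e_{|S|}(r)\prod_{i\in S}z_i ,$$
where $e_k$ is the elementary symmetric function. We call
$$g(k)=k!\,e_k(r_1,\dots,r_K),\qquad k=0,1,2,\dots$$
a *Grace weight*. For example, $r_1=\dots=r_K=1/K$ gives
$$g(k)=\prod_{l=0}^{k-1}\Big(1-\frac lK\Big).\tag{1}$$

**1 Proposition** (Pólya-Schur).

*Let $g(k)\ge0$ and $g(0)=1$. The map $x^k\mapsto g(k)x^k$ sends every polynomial with only real zeros to such a polynomial (or to $0$) if and only if $g$ is a pointwise limit of Grace weights.*

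See [14]. ∎

The next statement explains the choice of model, and is not needed for the later proofs. It is a simple instance of the principle that generators of semigroups preserving stability have order at most two, which I know from work of Purbhoo [6].

**2 Proposition** (admissible interactions).

*Let $V$ be a real function on $\{0,1,2,\dots\}$ with $V(0)=0$. Then $e^{-\beta V}$ is a limit of Grace weights for every $\beta>0$ if and only if $V(k)=\frac U2k(k-1)+vk$ with $U\ge0$.*

The property in Proposition 1 is preserved by products and by limits, and it holds for $e^{-\beta vk}$. The $\lfloor\beta UK\rfloor$-th power of (1) tends to $e^{-\beta Uk(k-1)/2}$ as $K\to\infty$. This proves sufficiency.

Conversely, suppose that
$$p_\beta(x)=\sum_{k=0}^d\binom dke^{-\beta V(k)}x^k$$
has only real zeros $\xi_1,\dots,\xi_d$. Since $p_\beta=(1+x)^d+O(\beta)$, we have $\sum_j(\xi_j+1)^2=O(\beta)$ as $\beta\to0$. Hence $p_\beta(-1)=O(\beta^{d/2})$. For $d\ge3$ this forces
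$$\sum_k(-1)^k\binom dkV(k)=0 .$$
By Newton's interpolation formula, $V$ is a polynomial of degree at most 2. The discriminant for $d=2$ gives $U\ge0$. ∎

We now attach to each site $i$ a Grace weight $g_i$, with parameters $r_{i1},\dots,r_{iK_i}$. The pairs $c=(i,\alpha)$ with $1\le\alpha\le K_i$ are called *cells*, and $R=\sum_iK_i$ is their number. Let $M$ be an $n\times n$ matrix with strictly positive entries, and put
$$\kappa=\max M_{ij}/\min M_{ij}.$$
Define operators on $\mathcal P_N$ by
$$Wx^k=\prod_ig_i(k_i)\,x^k,\qquad\Gamma(M)x^k=\prod_i\Big(\sum_jM_{ij}x_j\Big)^{k_i}.$$
For a fixed integer $L\ge2$, put
$$Y_N=\operatorname{tr}_{\mathcal P_N}\big(W\Gamma(M)\big)^L .$$

Consider the *points* $(s,c)$, where $c$ is a cell and $s\in\mathbf Z/L\mathbf Z$ is the *layer*. Let $B(z)$ be the $LR\times LR$ matrix, indexed by points, whose only nonzero entries are
$$B_{(s,c),(s,c)}=1,\qquad B_{(s,i,\alpha),(s+1,j,\alpha')}=M_{ij}\,r_{j\alpha'}\times\begin{cases}z&\text{if }s=0,\\1&\text{otherwise.}\end{cases}$$

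**3 Proposition** (permanent formula).

*We have*
$$\operatorname{per}B(z)=\sum_{N=0}^RY_Nz^N ,$$
*and $Y_N>0$ for $0\le N\le R$. More precisely, consider the permutations that move exactly $k_i$ points $(0,i,\alpha)$ for each $i$. Their total weight in $\operatorname{per}B(1)$ is the diagonal entry of $(W\Gamma(M))^L$ at $x^k$.*

For $k,k'$ of the same total degree, let $M[k,k']$ be the matrix in which row $i$ of $M$ is repeated $k_i$ times and column $j$ is repeated $k'_j$ times. Expanding the product that defines $\Gamma(M)$ gives
$$\Gamma(M)x^k=\sum_{k'}\frac{\operatorname{per}M[k,k']}{k'!}\,x^{k'} .$$
Therefore
$$W\Gamma(M)x^k=\sum_{k'}\operatorname{per}M[k,k']\prod_je_{k'_j}(r_{j1},\dots,r_{jK_j})\;x^{k'}.\tag{2}$$

A permutation of nonzero weight either fixes a point or sends it to the next layer. It thus maps the set $S_s$ of moved points of layer $s$ bijectively onto $S_{s+1}$. All the $S_s$ have the same cardinality $N$, and the weight contains the factor $z^N$.

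Let $k^s_i$ be the number of cells of site $i$ in $S_s$. Summing over the bijections $S_s\to S_{s+1}$ gives, apart from the factor $z^N$,
$$\operatorname{per}M[k^s,k^{s+1}]\prod_{c\in S_{s+1}}r_c .$$
Summing next over the sets $S_s$ with given $k^s$ produces the elementary symmetric functions in (2). What remains is the matrix product that defines the diagonal entry.

Finally, $Y_N>0$ for $N\le R$ because all $M_{ij}$ and $r_c$ are positive. ∎

**4 Proposition** (exchange inequality).

*If $0\le a<N<b\le R$, then*
$$Y_aY_b\le C\,Y_NY_{a+b-N},\qquad C=2LR(1+R^4)\kappa^2 .$$

We regard permutations as perfect matchings of the bipartite graph of $B(1)$, which has a left and a right copy of each point. Call an edge *marked* if it joins a left point of layer 0 to a right point of layer 1. All $R^2$ such pairs are edges. By Proposition 3, $Y_N$ is the total weight of the matchings with $N$ marked edges.

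Let $m,m'$ be matchings with $a$ and $b$ marked edges. We construct matchings $\mu,\mu'$ with $N$ and $a+b-N$ marked edges. The encoding follows Jerrum and Sinclair [10], with an additional step that cuts one cycle in two.

The symmetric difference of $m$ and $m'$ is a union of disjoint alternating cycles. Fix an order of the left points, and order the cycles by their first left point. The *charge* of a cycle is the number of its marked edges in $m'$ minus the number of its marked edges in $m$. The charges add up to $b-a$.

Let $\gamma$ be the first cycle at which the running sum of the charges is at least $N-a$. Let $q$ be its charge, and let $d$ be $N-a$ minus the sum of the earlier charges. Then $1\le d\le q$.

If $d=q$, we obtain $\mu,\mu'$ by exchanging $m$ and $m'$ on $\gamma$ and on all earlier cycles.

Suppose $d<q$. Go round $\gamma$ from its first left point, in the direction in which the edges of $m'$ run from left to right. Count $+1$ at each marked edge of $m'$ and $-1$ at each marked edge of $m$. The count goes from $0$ to $q\ge d+1$ by unit steps. Let $uv$ be the edge at which it first reaches $1$, and $u'v'$ the edge at which it first reaches $d+1$, with $u,u'$ on the left. These are distinct marked edges of $m'$.

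Replace them by the marked edges $u'v$ and $uv'$. This gives a perfect matching $m''$, still with $b$ marked edges. The arc of $\gamma$ from $v$ to $u'$ begins and ends with edges of $m$, and contributes $d-1$ to the count. Together with $u'v$, it forms a cycle $\gamma'$ that alternates between $m$ and $m''$ and has charge $d$. We obtain $\mu,\mu'$ by exchanging $m$ and $m''$ on $\gamma'$ and on the cycles earlier than $\gamma$.

In both cases $\mu$ has $N$ marked edges and $\mu'$ has $a+b-N$. Exchanges preserve the product of the two weights. The passage from $m'$ to $m''$ preserves the factors $r_c$ and alters two entries of $M$. Hence
$$\operatorname{wt}(m)\operatorname{wt}(m')\le\kappa^2\operatorname{wt}(\mu)\operatorname{wt}(\mu').$$

It remains to count the pairs $(m,m')$ that give the same $(\mu,\mu')$. Specify the first left point of $\gamma$, for which there are at most $LR$ choices. Specify also the four points $u,v,u',v'$, or the fact that no replacement was made, for which there are at most $1+R^4$ choices.

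These data and the multiset of edges $\mu+\mu'$ determine the multiset $m+m'$. They therefore determine the common edges of $m$ and $m'$, the alternating cycles, and $\gamma$. On the cycles before $\gamma$ we have $m'=\mu$, and on those after $\gamma$ we have $m=\mu$. On $\gamma$ there are two possibilities. So there are at most $2LR(1+R^4)$ preimages, and summing over $m,m'$ proves the inequality. ∎

For $z>0$ we write
$$\pi_N(z)=\frac{Y_Nz^N}{\operatorname{per}B(z)} .$$
This is the probability of $N$ marked edges when a matching is drawn according to its weight in $B(z)$.

**5 Lemma** (choice of activity).

*Let $1\le N<R$, and suppose that the nonzero entries of $B(1)$ lie in $[\rho,1/\rho]$. Then there is $z_*>0$ such that*
$$\pi_N(z_*)\ge\frac1{C(R+1)},\qquad|\log z_*|\le LR\log(LR/\rho^2).$$

As $z$ increases from $0$ to $\infty$, the function $\max_{a<N}Y_az^{a-N}$ decreases continuously from $\infty$ to $0$. The function $\max_{b>N}Y_bz^{b-N}$ increases continuously from $0$ to $\infty$. Let $z_*$ be the point where they have a common value $y$, attained at indices $a<N<b$.

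Put $y_k=Y_kz_*^{k-N}$, so that $y_k\le y$ for all $k\ne N$. Proposition 4 gives
$$y^2=y_ay_b\le C\,y_N\,y_{a+b-N}\le C\,y_N\max(y,y_N).$$
Thus $y\le Cy_N$. Each of the $R+1$ numbers $y_k$ is then at most $Cy_N$, which is the first assertion.

For the second, note that $z_*^{b-a}=Y_a/Y_b$, and that
$$\rho^{LR}\le Y_k\le(LR/\rho)^{LR}\qquad(0\le k\le R).$$
∎

**6 Proposition** (approximation at fixed $N$).

*Suppose that $M$ and the $r_c$ are rational, and let $1\le N<R$ and $0<\varepsilon,\delta<1$. There are randomized algorithms for the following two tasks.*

*(a) Approximate $Y_N$ within a factor $e^{\pm\varepsilon}$, with probability at least $1-\delta$.*

*(b) Sample $k$, with $\sum k_i=N$, within total variation distance $\varepsilon$ of the law proportional to the diagonal entries of $(W\Gamma(M))^L$.*

*Their running time is polynomial in $L$, $R$, $\kappa$, $1/\varepsilon$, $\log(1/\delta)$ and the length of the input.*

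Put $p=1/(3C(R+1))$, and consider the grid
$$z=(1+1/R)^h,\qquad h\in\mathbf Z,\quad|h|\le2LR^2\log(LR/\rho^2)+1 .$$
It has polynomially many points, each of polynomial length.

Some grid point is within a factor $1+1/R$ of $z_*$. In passing from $z_*$ to this point, each ratio $Y_kz^k/Y_Nz^N$ changes by a factor at most $(1+1/R)^R<3$. So $\pi_N\ge p$ there, by Lemma 5.

Using the sampler of Theorem A1 and Hoeffding's inequality, estimate $\pi_N(z)$ to additive error $p/4$ at every grid point. Keep the point $z$ with the largest estimate. Except with probability $\delta/3$, it satisfies $\pi_N(z)\ge p/2$.

At this $z$, estimate $\pi_N(z)$ to additive error $\varepsilon p/20$ by sampling. Estimate $\operatorname{per}B(z)$ to relative error $\varepsilon/10$ by Theorem A1. Each step can be made to fail with probability at most $\delta/3$. Since
$$Y_N=z^{-N}\,\pi_N(z)\operatorname{per}B(z),$$
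this proves (a).

For (b), find $z$ in the same way with $\delta=\varepsilon$, and use the sampler with total variation error $\varepsilon p/20$. Draw matchings until one has $N$ marked edges, stopping with an arbitrary output after $O(p^{-1}\log(3/\varepsilon))$ attempts. Output the number of moved points of layer 0 at each site. By Proposition 3, this has the required law up to $\varepsilon$. ∎

## II. The Bose-Hubbard model.

Replacing $H$ by $H/J$ and $\beta$ by $\beta J$, we may assume in the proofs that $J=1$ and $\beta\ge1$. Write
$$H=d\Gamma(h)+I,$$
where
$$h_{ij}=v_i\delta_{ij}-t_{ij},\qquad d\Gamma(h)=\sum_{i,j}h_{ij}a_i^*a_j,\qquad I=\sum_i\frac{U_i}2n_i(n_i-1).$$
Here $t_{ii}=0$ and $\|h\|\le2$. For $0<\tau\le1/2$ we choose
$$M_{ij}=\delta_{ij}-\tau h_{ij}+\frac{\tau^2}n,\qquad K_i=\Big\lceil\frac1{\tau U_i+\tau^2}\Big\rceil,\qquad r_{i\alpha}=\frac1{K_i}.\tag{3}$$
Thus each $g_i$ is of the form (1). From (3) we obtain
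$$\kappa\le\frac{2n}{\tau^2},\qquad\frac1{2\tau}\le K_i\le\frac2{\tau^2},\qquad\Big|\frac1{K_i}-\tau U_i\Big|\le4\tau^2.\tag{4}$$

**7 Lemma** (one time step).

*There are absolute constants $c_0,c_1$ with the following property. If $b\ge1$ and $\tau\le1/(c_1b^2)$, then $R>b$, and on each $\mathcal P_N$ with $N\le b$ the operator $W$ is positive definite and*
$$W^{1/2}\Gamma(M)W^{1/2}=e^{-\tau H'_N},$$
*where $H'_N$ is self-adjoint and $\|H'_N-H_N\|\le c_0b^4\tau$.*

All constants implied by $O(\cdot)$ below are absolute. If $c_1>2$, then (4) gives $K_i>b$ for all $i$. Hence $R>b$ and $W>0$ on $\mathcal P_N$.

The matrix $M$ is symmetric, with $\|M-1\|\le3\tau$ and $\|M-1+\tau h\|=\tau^2$. On $\mathcal P_N$, the operator $\Gamma(M)$ is the restriction of $M^{\otimes N}$ to symmetric tensors. It is therefore self-adjoint, and
$$\Gamma(M)=1-\tau\,d\Gamma(h)+O(b^2\tau^2).$$

The eigenvalue of $W$ at $x^k$ is a product of factors $1-l/K_i$. The subtracted quantities are nonnegative, and their sum is
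$$\sum_i\frac{k_i(k_i-1)}{2K_i}\le b^2\tau .$$
By (4), this sum differs from the eigenvalue of $\tau I$ by $O(b^2\tau^2)$. Hence
$$W^{1/2}=1-\tfrac12\tau I+O(b^4\tau^2).$$

Multiplying these expansions gives
$$W^{1/2}\Gamma(M)W^{1/2}=1-\tau H_N+O(b^4\tau^2),\qquad\|\tau H_N\|=O(b^2\tau).$$
For $c_1$ large, the power series of the logarithm converges at this self-adjoint operator and gives the assertion. ∎

Given $b\ge1$ and $0<\eta\le1$, take
$$L=\lceil c_2b^4\beta^2/\eta\rceil,\qquad\tau=\beta/L,\qquad c_2=\max(c_0,c_1,2).\tag{5}$$
Then Lemma 7 applies, and $\beta\|H'_N-H_N\|\le\eta$ for $N\le b$.

Since $W$ is diagonal, $(W\Gamma(M))^L$ and $e^{-\beta H'_N}$ have the same diagonal entries. In particular $Y_N=\operatorname{tr}e^{-\beta H'_N}$, and the min-max principle gives
$$e^{-\eta}Z_N\le Y_N\le e^{\eta}Z_N\qquad(N\le b).\tag{6}$$
By (4) and (5), the quantities $L$, $R$, $\kappa$ and $C$ are bounded by fixed polynomials in $n,b,\beta,1/\eta$.

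**8 Theorem** (partition function and sampling).

*Let the parameters of $H$ and $\beta>0$ be rational, and let $0<\varepsilon,\delta<1$. There are classical randomized algorithms for the following two tasks.*

*(a) Approximate $Z_N$ within a factor $e^{\pm\varepsilon}$, with probability at least $1-\delta$.*

*(b) Sample $(n_1,\dots,n_n)$ within total variation distance $\varepsilon$ of its law in the state $e^{-\beta H_N}/Z_N$.*

*Their running time is polynomial in $n$, $N$, $\beta J$, $1/\varepsilon$, $\log(1/\delta)$ and the length of the input.*

The case $N=0$ is trivial. Otherwise use (3) and (5) with $b=N$ and $\eta=\varepsilon^2/4$, and apply Proposition 6 with accuracy $\varepsilon/2$. Part (a) follows from (6).

For (b), put $\sigma=e^{-\beta H_N}/Z_N$ and $\sigma'=e^{-\beta H'_N}/Y_N$. Their relative entropy is
$$\beta\operatorname{tr}\sigma(H'_N-H_N)+\log(Y_N/Z_N)\le2\eta .$$
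The quantum Pinsker inequality gives $\|\sigma-\sigma'\|_1\le2\sqrt\eta=\varepsilon$. The diagonals of $\sigma$ and $\sigma'$ are therefore within total variation distance $\varepsilon/2$. Proposition 6(b) samples the diagonal of $\sigma'$ to within $\varepsilon/2$. ∎

**9 Corollary** (ground state energy and correlations).

*(a) Let $J$ bound all the $\sum_jt_{ij}$, $U_i$, $|v_i|$. Then $E_N$ can be approximated to additive error $\varepsilon J$, with probability at least $1-\delta$, in time polynomial in $n$, $N$, $1/\varepsilon$, $\log(1/\delta)$ and the length of the input. The ground state energy problem is thus in promise-BPP.*

*(b) Each entry $\langle a_i^*a_j\rangle$ of the one-particle density matrix of $e^{-\beta H_N}/Z_N$ can be approximated to additive error $\varepsilon$, with the same probability and the same type of time bound as in Theorem 8.*

Take $J=1$ and $N\ge1$. Since $\dim\mathcal P_N\le n^N$, we have
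$$E_N-\frac{N\log n}\beta\le-\frac{\log Z_N}\beta\le E_N .$$
Theorem 8 with $\beta=\lceil2Nn/\varepsilon\rceil$ and accuracy $\varepsilon/2$ proves (a).

For (b), let $O=\frac12(a_i^*a_j+a_j^*a_i)$, so that $\|O\|\le N$ on $\mathcal P_N$. The Gibbs state is a real symmetric matrix in the occupation basis, so $\langle O\rangle=\langle a_i^*a_j\rangle$. For $0\le s\le1$, the operator $H-sO$ belongs to our class, with $J=2$.

The function $\varphi(s)=\log\operatorname{tr}_{\mathcal P_N}e^{-\beta(H-sO)}$ satisfies $\varphi'(0)=\beta\langle O\rangle$. By Duhamel's formula and Hölder's inequality, $0\le\varphi''\le\beta^2N^2$. Therefore
$$\Big|\frac{\varphi(s)-\varphi(0)}{\beta s}-\langle O\rangle\Big|\le\frac{\beta N^2s}2 .$$
Choose $s=\varepsilon/(\beta N^2)$, and compute $\varphi(0)$ and $\varphi(s)$ to within $\beta s\varepsilon/4$ by Theorem 8. ∎

**10 Theorem** (convexity in the number of particles).

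*There is an absolute constant $c$ such that, for all $0\le a<N<b$,*
$$Z_aZ_b\le(2nb\beta J)^c\,Z_N\,Z_{a+b-N}.\tag{7}$$
*Moreover, for all $N\ge1$,*
$$E_{N-1}+E_{N+1}\ge2E_N.\tag{8}$$

Use (3) and (5) with $\eta=1$. Proposition 4 and (6) give
$$Z_aZ_b\le e^4C\,Z_NZ_{a+b-N}.$$
The factor $e^4C$ is bounded by a fixed power of $2nb\beta$. This is (7).

Now take $a=N-1$ and $b=N+1$, and let $\beta\to\infty$. Since $-\beta^{-1}\log Z_k\to E_k$ and the prefactor in (7) grows only polynomially, we obtain (8). ∎

Inequality (7) excludes, on every graph, the usual signature of coexisting phases of different density. The canonical weight at the midpoint of two particle numbers cannot fall below the geometric mean of their weights by a factor exponentially small in a power of the volume. Inequality (8) says that the chemical potential $E_{N+1}-E_N$ never decreases with $N$. For $N<n$ it extends to hard-core bosons by letting all $U_i\to\infty$.

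## A. Appendix.

**A1 Theorem** (permanents).

*Let $B$ be a square matrix with nonnegative rational entries and positive permanent, and let $0<\varepsilon,\delta<1$. There is a randomized algorithm that approximates $\operatorname{per}B$ to relative error $\varepsilon$ with probability at least $1-\delta$. There is also one that outputs a permutation whose law is within total variation distance $\varepsilon$ of*
$$\sigma\mapsto\frac{\prod_uB_{u\sigma(u)}}{\operatorname{per}B}.$$
*Both run in time polynomial in the length of $B$, $1/\varepsilon$ and $\log(1/\delta)$.*

The first statement is the main theorem of [11]. The second follows from it by choosing the values of $\sigma$ one at a time, since each conditional probability is an entry of $B$ times a ratio of permanents of submatrices. ∎
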